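\documentclass[twoside]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{THEOREM}[section]
\newtheorem{lemma}[theorem]{LEMMA}
\newtheorem{prop}[theorem]{PROPOSITION}
\newtheorem{definition}[theorem]{DEFINITION}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\DD}{\mathbb D}
\newcommand{\HH}{\mathcal H}
\newcommand{\lev}{\operatorname{lev}}
\newcommand{\LS}{\mathrm{LS}}
\newcommand{\bull}{\hfill$\Box$}
\newcommand{\proof}{\noindent{\it Proof:} }
\begin{document}

\title{Low-Energy Expansions for Schr\"odinger Operators in Two Dimensions: Global Uniqueness in Inverse Backscattering}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove global uniqueness theorems for the inverse backscattering problem in the plane. The data are the values of the scattering amplitude in the backward direction, on an arbitrarily small set of energies and directions with nonempty interior. They determine every compact Dirichlet obstacle with connected exterior, up to a set of capacity zero. For Lipschitz obstacles they also determine the hidden magnetic fluxes modulo $2\pi$, when these are multiples of $\pi$ with sum zero. They determine an electric potential in the class of nonnegative compactly supported potentials that behave regularly at the edge of their supports. No smallness, symmetry or ordering is assumed. This extends to attractive and sign-changing potentials, outside countable sets of coupling constants. Finally, the data distinguish a generic real potential from every other real compactly supported potential. The case of two completely arbitrary real potentials is not settled.
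\end{abstract}

\section{Introduction}

The subject of this paper is inverse scattering for a quantum particle that moves in the plane outside a compact obstacle $K$, under an electric potential $V$ and a magnetic potential $A$. Ballesteros and Weder \cite{BW}, with the time-dependent method of \cite{EW}, reconstruct the exterior magnetic field and the fluxes modulo $2\pi$ from the high-velocity limit of the scattering operator. They also obtain $V$ if the long-range part of $A$ is known. Their obstacle is given in advance, and it consists of a convex set and finitely many points. Unknown obstacles are treated in \cite{EIO}, and the theorem of Bukhgeim \cite{Bu} yields a compactly supported $V$ from the amplitude at one energy. In all these results the outgoing direction varies independently of the incoming one. We ask what can be determined, at bounded energies, from the waves that return in the direction they came from.

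This is the inverse backscattering problem. Its data depend on as many variables as the potential, and in the Born approximation they are the Fourier transform of $V$. Uniqueness for the exact problem is a long-standing question. Eskin and Ralston \cite{ER3,ER2} proved local injectivity near generic potentials, in three and in two dimensions. In three dimensions, Stefanov proved uniqueness when $V_1\ge V_2$ \cite{St1} and for generic pairs \cite{St2}, and Rakesh and Uhlmann \cite{RU} proved it when the angular derivatives of $V_1-V_2$ are controlled by $V_1-V_2$. Singularities of $V$ in the plane are recovered in \cite{OPS}. For obstacles, the high-frequency asymptotics of Majda \cite{Ma} give uniqueness in the strictly convex case. See \cite{HKS,KR} for further partial results.

We solve the obstacle problem in the plane with no geometric restriction. For potentials we prove global uniqueness in an explicit class whose members may be arbitrarily large and rough, with no hypothesis relating the two potentials. We also replace generic local uniqueness by uniqueness among all real compactly supported potentials. We do not know of earlier proofs of these statements.

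The proofs have three steps.
\begin{enumerate}
\item The planar resolvent has a logarithmic branch point at zero energy. Continuing the data around it, we obtain the backward values of the kernels of \emph{all powers} of a self-adjoint operator $F(k)$ that encodes the scattering matrix. For a simple eigenvalue this gives the square of the eigenfunction. The leading eigenvalue already determines the obstacle.
\item As $k\to0$ the other eigenvalues come in pairs, which may coincide for all $k$. For each pair we only know a product of two functions. We show that the resulting ambiguity forces a \emph{periodic} discrepancy in the coefficients of certain orthogonal harmonic polynomials.
\item An asymptotic formula for these polynomials excludes such a discrepancy. The Cauchy data at zero energy then coincide, and Bukhgeim's theorem applies.
\end{enumerate}
Several ingredients are classical. The logarithmic branching and low-energy expansions are studied in \cite{BGD,CD,CH}. Our zero-energy matrix is an analogue of the generalized polarization tensors \cite{AK}. The normal form in step 2 comes from the QR algorithm, and periodic sequences appear in a similar way in deformations of the Fourier matrix \cite{TZ}. The last step for obstacles is Schiffer's argument \cite{CK}.

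\subsection{Description of the Model and Main Results}

\paragraph{Description of the Model.}
A \emph{Lipschitz obstacle} is the closure of a bounded, possibly empty, open set with Lipschitz boundary. A set of logarithmic capacity zero is called \emph{polar}.

\begin{definition}[Scatterers]\label{scatterer}{\rm
A scatterer is a triple $(K,A,V)$ with the following properties.
\begin{itemize}
\item $K\subset\R^2$ is compact and $\Lambda=\R^2\setminus K$ is connected.
\item $V\in L^\infty(\R^2)$ is real and has compact support.
\item Either $A=0$, or $K$ is a Lipschitz obstacle, $A\in C_0^\infty(\R^2;\R^2)$, $\operatorname{curl}A=0$ in $\Lambda$, and the circulation of $A$ around each component of $K$, called its flux, belongs to $\pi\Z$.
\end{itemize}
The scatterer $(\emptyset,0,V)$ is called a potential and is denoted by $V$.}
\end{definition}
Since $A$ has compact support, the fluxes add up to zero. The Hamiltonian is $H=(-i\nabla-A)^2+V$, with form domain $H^1_0(\Lambda)$. For $k>0$ and $\omega\in\mathbb S^1$, the scattering solution of $H\psi=k^2\psi$ defines the amplitude $f$ by
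\[
\psi(x)=e^{ik\omega\cdot x}+f(k,x/|x|,\omega)\,\frac{e^{ik|x|}}{|x|^{1/2}}+O(|x|^{-3/2}).
\]

\begin{definition}[Backscattering Data]{\rm
Two scatterers have the same backscattering data if $f_1(k,-\omega,\omega)=f_2(k,-\omega,\omega)$ for all $(k,\omega)$ in some nonempty open subset of $(0,\infty)\times\mathbb S^1$.}
\end{definition}

We write $a\asymp b$ if $C^{-1}b\le a\le Cb$ for a constant $C>0$.

\begin{definition}[Definite Edge]\label{edge}{\rm
A potential $V$ has a definite edge if it vanishes outside a nonempty bounded open set $\Omega$ and, for one choice of the sign, one of the following holds in $\Omega$ near $\partial\Omega$.
\begin{itemize}
\item[(i)] $\Omega$ has Lipschitz boundary, and $\pm V\asymp\operatorname{dist}(\cdot,\partial\Omega)^\beta$ for some $\beta\ge0$.
\item[(ii)] $\Omega=\{\rho>0\}$ with $\rho$ smooth and $\nabla\rho\ne0$ on $\partial\Omega$, and $\pm V\asymp\varphi(\rho)$ for some bounded measurable $\varphi:(0,\infty)\to(0,\infty)$.
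\end{itemize}}
\end{definition}
The set $\Omega$ need not be connected, and nothing is required of $V$ away from a thin layer along $\partial\Omega$. Case (i) with $\beta=0$ describes a jump at the edge. Case (ii) with $\varphi(t)=e^{-1/t}$ includes functions in $C_0^\infty$.

\paragraph{Main Results.}\mbox{}

\noindent{\bf Unique Determination of the Obstacle and the Fluxes:} The first theorem is proved in Section \ref{secobs}.

\begin{theorem}\label{thobs}
Suppose that $(K_1,A_1,V_1)$ and $(K_2,A_2,V_2)$ have the same backscattering data.
\begin{itemize}
\item[(a)] If $A_j=0$ and $V_j=0$, then $K_1\setminus K_2$ and $K_2\setminus K_1$ are polar.
\item[(b)] If the $K_j$ are Lipschitz obstacles and $V_1=V_2\ge0$, then $K_1=K_2$, and the fluxes of $A_1$ and $A_2$ through each component agree modulo $2\pi$.
\end{itemize}
\end{theorem}
Part (a) is optimal, since polar sets do not affect $H$.

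\noindent{\bf Unique Determination of the Electric Potential:} The next three theorems are proved in Section \ref{secpot}.

\begin{theorem}\label{thpos}
Two nonnegative potentials with definite edges and the same backscattering data are equal.
\end{theorem}
The two supports, and the rates of vanishing at the two edges, are unknown and unrelated. The sign condition can be dropped at the cost of exceptional coupling constants.

\begin{theorem}\label{threg}
Two potentials that are regular in the sense of Definition \ref{regular} and have the same backscattering data are equal. Let $W\ge0$ have a definite edge, and let $W'$ be any potential supported in a compact subset of the corresponding set $\Omega$. Then $W$ is regular, and $\lambda W$ and $W+\lambda W'$ are regular for all but countably many $\lambda\in\R$.
\end{theorem}

\begin{theorem}\label{thgen}
Fix a closed disc, and let $\mathcal X$ be the space of real $L^\infty$ functions, or that of real $C^\infty$ functions, supported in it. There is a dense $G_\delta$ set $\mathcal O\subset\mathcal X$ with the following property. If $V_1\in\mathcal O$ and $V_2$ is \emph{any} potential with the same backscattering data, then $V_1=V_2$. On every straight line through a point of $\mathcal O$, only countably many points lie outside $\mathcal O$.
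\end{theorem}

\subsection{Notation}
We identify $\R^2$ with $\C$. The unit disc is $\DD$, and $\partial$ is the complex derivative with respect to $x\in\C$. The pairing $\langle\cdot,\cdot\rangle$ between distributions and functions is bilinear. On $L^2(\mathbb S^1)$, with normalized measure $dw$, we use the symmetric bilinear form
\[
[g,g']=\int g(w)g'(-w)\,dw .
\]
An operator $F$ is said to have kernel $\kappa$ if $(Fg)(w)=[\kappa(w,\cdot),g]$. The space of complex harmonic polynomials of degree at most $N$ is $\HH_N$. After a dilation, we assume that the obstacles and the supports of the potentials being compared lie in $\{|x|<1/2\}$.

\section{The Scattering Amplitude}

\subsection{A Two-Parameter Lippmann--Schwinger Equation}

The series of the Hankel function gives
\[
\tfrac i4H_0^{(1)}(k|x|)=G_{k^2,\zeta(k)}(x),\qquad
\zeta(k)=\frac i4-\frac1{2\pi}\Big(\log\frac k2+\gamma\Big),
\]
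where $\gamma$ is Euler's constant and
\[
G_{E,\zeta}(x)=\Big(\zeta-\frac1{2\pi}\log|x|\Big)J_0(\sqrt E|x|)+b_0(E|x|^2).
\]
Here $b_0$ is a real entire function with $b_0(0)=0$. For all $(E,\zeta)\in\C^2$, $G_{E,\zeta}$ is a fundamental solution of $-\Delta-E$. We treat $E$ and $\zeta$ as independent parameters.

The kernel $G_{0,0}(x-y)$ is the sum of the Green function of $\DD$ and the positive semidefinite kernel $-\frac1{2\pi}\log|1-x\bar y|$. Hence
\begin{equation}\label{coercive}
\langle\sigma,G_{0,0}*\bar\sigma\rangle\ge c\|\sigma\|_{H^{-1}}^2,\qquad \operatorname{supp}\sigma\subset\{|x|\le1/2\}.
\end{equation}

Let $\mathcal V=(-i\nabla-A)^2+V+\Delta$, an operator of order at most one. Let $X$ be the space of elements of $H^{-1}(\R^2)$ supported in $K$. It is the annihilator of $H_0^1(\Lambda)$. Given $u\in H^1(\DD)$, the problem $\LS(E,\zeta)$ is to find $(\psi,\sigma_K)\in H^1(\DD)\times X$ with
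\begin{equation}\label{LS}
\psi=u-G_{E,\zeta}*\sigma,\qquad \sigma=\mathcal V\psi+\sigma_K,\qquad \langle X,\psi\rangle=0 .
\end{equation}
The last equation is the Dirichlet condition. The operator
\[
(\psi,\sigma_K)\mapsto(\psi+G_{E,\zeta}*\sigma,\ \psi|_X)\in H^1(\DD)\times X^*
\]
is entire in $(E,\zeta)$. It is invertible when $\mathcal V=0$ and $E=\zeta=0$, by \eqref{coercive}, and in general it differs from this case by a compact operator. So it is Fredholm of index zero. When it is invertible we say that $\LS(E,\zeta)$ is \emph{well posed}, and we put
\[
Tu=\sigma,\qquad M_{E,\zeta}(u,u')=\langle Tu,u'\rangle .
\]
If $u$ is defined on $\R^2$, we extend $\psi$ by \eqref{LS}.

\begin{lemma}\label{basic}
\begin{itemize}
\item[(a)] For $k>0$, $\LS(k^2,\zeta(k))$ is well posed and
\[
f(k,\omega',\omega)=-e^{i\pi/4}(8\pi k)^{-1/2}\,M_{k^2,\zeta(k)}(e^{ik\omega\cdot x},e^{-ik\omega'\cdot x}).
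\]
In particular, $f$ is real analytic.
\item[(b)] If $V\ge0$, then $\LS(0,0)$ is well posed. Moreover $M_{0,0}(1,1)>0$, unless $K$ is polar and $V=0$.
\item[(c)] If $E,\zeta$ are real and $\LS(E,\zeta)$ is well posed, then $M_{E,\zeta}$ is a real symmetric form on the solutions of $(\Delta+E)u=0$ in $\R^2$.
\end{itemize}
\end{lemma}

\proof (a) A solution with $u=0$ is outgoing. It vanishes by Rellich's theorem and unique continuation. The formula follows from the asymptotics of $H_0^{(1)}$.

(b) Let $\psi$ solve \eqref{LS} with $u$ equal to a constant $c\in\{0,1\}$. For $r=|x|>1/2$,
\begin{equation}\label{multipole}
\psi=c+\frac q{2\pi}\log r+\sum_{n\ne0}\beta_nr^{-|n|}e^{in\vartheta},\qquad q=\langle\sigma,1\rangle .
\end{equation}
Green's formula gives
\[
\int_\DD|(\nabla-iA)\psi|^2+V|\psi|^2=cq-2\pi\sum|n||\beta_n|^2 .
\]
So $cq\ge0$. If $cq=0$, all $\beta_n$ vanish, and $|\psi|=c$ in $\DD$ by the diamagnetic inequality. For $c=0$ this proves uniqueness. For $c=1$ it implies that $V=0$ and $K$ is polar.

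(c) With primes denoting the solution for $u'$,
\[
M_{E,\zeta}(u,\bar u')=\langle\mathcal V\psi,\bar\psi'\rangle+\langle\sigma,G_{E,\zeta}*\bar\sigma'\rangle ,
\]
which is Hermitian. It remains to prove reality. By the condition on the fluxes, $\chi(x)=\exp(2i\int_\infty^xA)$ is single valued in $\Lambda$. The function $\psi^\sharp=\chi\bar\psi$, extended by zero to $K$, satisfies the same equation and boundary condition as $\psi$. Also $d=\psi^\sharp-\bar\psi$ has compact support. Put $\sigma^\sharp=(\Delta+E)\psi^\sharp=\bar\sigma+(\Delta+E)d$. Then $\psi^\sharp=\bar u-G_{E,\zeta}*\sigma^\sharp$, so that $T\bar u=\sigma^\sharp$. Since $(\Delta+E)d$ annihilates $\bar u'$, we get $M_{E,\zeta}(\bar u,\bar u')=\overline{M_{E,\zeta}(u,u')}$. \bull

\subsection{Continuation around Zero Energy}

Put $s=ik/2$ and $E=k^2$. For $|w|=1$, the plane wave with direction $\omega=\bar w$ is
\[
e_w(x)=e^{s(xw+\bar x/w)}=\sum_{m\in\Z}s^{|m|}h_m(x,E)\,w^m .
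\]
For $m\ge0$,
\[
h_m(x,E)=\sum_{j\ge0}\frac{s^{2j}x^{m+j}\bar x^j}{(m+j)!\,j!},
\]
and $h_{-m}$ is obtained by interchanging $x$ and $\bar x$. We write $h_m$ for $h_m(\cdot,0)$. Thus $h_m=x^m/m!$ and $h_{-m}=\bar h_m$.

Fix a real $\zeta_0$ and $\varepsilon>0$ such that, for the scatterers under consideration,
\begin{equation}\label{wp}
\LS(k^2,\zeta_0)\text{ is well posed for all complex }k\text{ with }0<|k|<\varepsilon .
\end{equation}
Let $F=F(k)$ be the compact operator on $L^2(\mathbb S^1)$ with kernel
\begin{equation}\label{kernel}
\kappa(w,w')=M_{E,\zeta_0}(e_w,e_{w'})=\sum_{m,n}s^{|m|+|n|}\,\mathsf M_{mn}(E)\,w^mw'^n ,
\end{equation}
where $\mathsf M_{mn}(E)=M_{E,\zeta_0}(h_m(\cdot,E),h_n(\cdot,E))$. By Lemma \ref{basic}(c) and analyticity, $\kappa$ is symmetric, and $F$ is self-adjoint for real $k$. We denote the kernel of $F^p$ by $\kappa_p$. For real $k$ and $\lambda\ne0$, let $\pi_\lambda$ be the kernel of the orthogonal projection onto $\ker(F-\lambda)$.

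Define $(\Gamma\sigma)(w)=\langle\sigma,e_w\rangle$ and $\Gamma'g=\int e_w\,g(-w)\,dw$. Then $F=\Gamma T\Gamma'$, and $\Gamma'\Gamma$ is convolution with $J_0(k|x|)$. Changing $\zeta_0$ to $\zeta_0+\eta$ in \eqref{LS} amounts to replacing $u$ by $u-\eta\Gamma'\Gamma\sigma$. So, if $1+\eta F$ is invertible, $\LS(E,\zeta_0+\eta)$ is well posed and its solution operator is
\begin{equation}\label{shift}
T-\eta\,T\Gamma'(1+\eta F)^{-1}\Gamma T .
\end{equation}
In particular,
\begin{equation}\label{diag}
M_{E,\zeta_0+\eta}(e_w,e_w)=\kappa(w,w)-\eta\big[\kappa(w,\cdot),(1+\eta F)^{-1}\kappa(\cdot,w)\big].
\end{equation}

\begin{prop}\label{powers}
Suppose that two scatterers satisfy \eqref{wp} and have the same backscattering data. Then, for $0<k<\varepsilon$ and $|w|=1$,
\[
\kappa_p^{(1)}(w,w)=\kappa_p^{(2)}(w,w)\quad(p\ge1),\qquad
\pi_\lambda^{(1)}(w,w)=\pi^{(2)}_\lambda(w,w)\quad(\lambda\ne0).
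\]
Every simple nonzero eigenvalue of $F_1$ is an eigenvalue of $F_2$. If it is simple for $F_2$ too, the two eigenprojections are equal.
\end{prop}

\proof Fix $w$, and let $b(k,\eta)$ be the difference of the right sides of \eqref{diag} for the two scatterers. Put $\eta(k)=\zeta(k)-\zeta_0$. By Lemma \ref{basic}(a), $b(k,\eta(k))=0$ for $0<k<\varepsilon$. By the analytic Fredholm theorem, this function is meromorphic on the universal covering of $\{0<|k|<\varepsilon\}$. So it vanishes identically there.

The operators $F_j(k)$ are single valued, whereas $\eta(k)$ increases by $i$ after each clockwise turn. Consequently, for fixed $k\in(0,\varepsilon)$,
\[
b(k,\eta(k)+i\ell)=0,\qquad \ell=0,1,2,\dots
\]
Self-adjointness gives $\|(1+\eta F_j)^{-1}\|\le|\eta|/|\operatorname{Im}\eta|$. Hence $\eta^{-2}b(k,\eta)$ is bounded and holomorphic in $\operatorname{Im}\eta>1/8$. Its zeros $\eta(k)+i\ell$ violate the Blaschke condition, because $\sum1/\ell=\infty$. So the meromorphic function $b(k,\cdot)$ is zero.

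The Taylor series of \eqref{diag} at $\eta=0$ is $\sum_{p\ge1}(-\eta)^{p-1}\kappa_p(w,w)$. Its residue at $\eta=-1/\lambda$ is $\pi_\lambda(w,w)$. This proves both identities.

If $\lambda$ is simple, $\pi_\lambda$ is symmetric and of rank one. Thus $\pi_\lambda(w,w')=g(w)g(w')$ with $g\ne0$ real analytic. The diagonal $g^2$ is not zero, and it determines $g$ up to sign. \bull

\section{Unique Determination of the Obstacle and the Fluxes}\label{secobs}

\noindent{\bf Proof of Theorem \ref{thobs}.}
By Lemma \ref{basic}(b) we can take $\zeta_0=0$, and then $F_j(k)$ is holomorphic at $k=0$. The kernel of $F_j(0)$ is the constant $\mathsf M^{(j)}_{00}(0)$. By Proposition \ref{powers} the two constants have a common value $q$. If $q=0$, both obstacles are polar (empty, in case (b)), and there is nothing to prove.

Let $q>0$. For small $k$, $F_j$ has exactly one eigenvalue near $q$, and it is simple. By Proposition \ref{powers}, the two operators share this eigenvalue $\lambda$ and its eigenfunction $g=1+O(k)$. By \eqref{kernel}, the coefficient of $w^n$ in $\lambda g=F_jg$ is $s^{|n|}(\mathsf M^{(j)}_{n0}(0)+O(k))$. It follows that
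\[
\langle T_11,h_n\rangle=\langle T_21,h_n\rangle,\qquad n\in\Z,
\]
at $E=\zeta=0$. These moments determine the expansion \eqref{multipole}. So the zero-energy solutions $\psi_j=1-G_{0,0}*T_j1$ agree for $|x|>1/2$, and they are not identically zero.

Let $\Lambda_0$ be the unbounded component of $\Lambda_1\cap\Lambda_2$. Locally in $\Lambda_0$ each $A_j$ is a gradient. Unique continuation for $-\Delta+V$ gives
\begin{equation}\label{gauge}
\psi_2(x)=\exp\Big(i\int_\infty^x(A_2-A_1)\Big)\psi_1(x)
\end{equation}
along every path in $\Lambda_0$.

(a) Here $\psi_j$ is a positive multiple of the Green function of $\Lambda_j$ with pole at infinity. It is positive in $\Lambda_j$, and it tends to zero at all points of $\partial\Lambda_j$ outside a polar set \cite{Ra}. The set $Z=\Lambda_1\cap\partial\Lambda_0$ is contained in $\partial\Lambda_2$. By \eqref{gauge}, $\psi_2$ does not tend to zero at any point of $Z$. So $Z$ is polar. A relatively closed polar set does not disconnect a domain, and $\Lambda_0$ is open and closed in $\Lambda_1\setminus Z$. Hence $\Lambda_1\setminus Z=\Lambda_0$, and $K_2\setminus K_1\subset Z$. The indices can be interchanged.

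(b) Now $|\psi_j|$ is subharmonic in $\Lambda_j$, continuous up to $\partial\Lambda_j$, and zero there. Suppose that the bounded open set $\Lambda_1\setminus\overline{\Lambda_0}$ is not empty. Each of its boundary points lies in $\partial\Lambda_1$ or in $\partial\Lambda_0\cap\partial\Lambda_2$. In both cases $\psi_1$ vanishes at that point, by \eqref{gauge}. The maximum principle and unique continuation give $\psi_1=0$, a contradiction. So $\Lambda_1\subset\overline{\Lambda_0}\subset\overline{\Lambda_2}$, and likewise $\Lambda_2\subset\overline{\Lambda_1}$. Thus $K_1=K_2$. Finally, \eqref{gauge} applied to closed paths shows that all circulations of $A_2-A_1$ belong to $2\pi\Z$. \bull

\section{The Low-Energy Normal Form}

From now on we consider only potentials. We write $M=M_{0,\zeta_0}$.

\begin{definition}{\rm
A potential is \emph{nondegenerate} if, for some real $\zeta_0$, $\LS(0,\zeta_0)$ is well posed and $M$ is a nondegenerate form on $\HH_N$ for every $N\ge0$. We then put $P_0=1$. For $m\ne0$, $P_m$ is the element of $h_m+\HH_{|m|-1}$ that is $M$-orthogonal to $\HH_{|m|-1}$. For $m\ge l\ge1$, $c_l(m)$ is the coefficient of $h_{m-l}$ in $P_m$.}
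\end{definition}
By \eqref{shift}, replacing $\zeta_0$ by $\zeta_0+\eta$ changes $M(h,h')$ into
\[
M(h,h')-\frac{\eta\,M(h,1)M(1,h')}{1+\eta M(1,1)} .
\]
So all real values of $\zeta_0$ but one can be used. The polynomials $P_m$, and the functionals $M(P_m,\cdot)$ with $m\ne0$, do not depend on the choice. A dilation only shifts $\zeta_0$, and therefore preserves nondegeneracy. When we compare two potentials we use a common $\zeta_0$.

\subsection{Block Diagonalization}

Matrices are indexed by $\Z\times\Z$ and divided into the blocks $\{0\},\{\pm1\},\{\pm2\},\dots$. The words \emph{diagonal} and \emph{triangular} refer to this block structure. The \emph{level} of an entry is $\lev(n,m)=\big||n|-|m|\big|$.

For a nondegenerate potential, Gaussian elimination gives a unique factorization
\[
\mathsf M(0)=LDL^T,
\]
with $L$ lower triangular with identity diagonal blocks, and $D$ diagonal with invertible blocks. We have $P_m=\sum_n(L^{-1})_{mn}h_n$, and hence
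\[
D_{mn}=M(P_m,P_n),\qquad c_l(m)=(L^{-1})_{m,m-l}.
\]
Since $M$ is real, $L_{-n,-m}=\overline{L_{nm}}$.

In this section we replace holomorphic functions of $s$ by their Taylor series, and we work over $\C[[s]]$. The symbol $O(s^d)$ means divisibility by $s^d$. A sequence converges if it is eventually constant modulo each power of $s$. Let $\mathcal A$ be the algebra of matrices $Y$ with $Y_{nm}=O(s^{\lev(n,m)})$. Put
\[
S=\operatorname{diag}(s^{|m|}),\qquad J_{mn}=[w^m,w^n]=(-1)^m\delta_{m+n,0}.
\]
Then $J=J^T=J^{-1}$, and the matrix of $F$ in the basis $w^m$ is $S\mathsf MSJ$.

\begin{lemma}\label{normal}
For a nondegenerate potential there are $U\in\mathcal A$ and a symmetric diagonal matrix $\mathsf D$ over $\C[[s]]$ such that
\[
U=1+O(s),\qquad U^TJU=J,\qquad S\mathsf MS=US\mathsf DSU^T,\qquad \mathsf D|_{s=0}=D .
\]
Let $u_{nm}$ be the coefficient of $s^{\lev(n,m)}$ in $U_{nm}$. Then, for $|n|\ge|m|$,
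\begin{equation}\label{Lu}
L_{nm}=u_{nm},\qquad (L^{-1})_{nm}=(-1)^{n+m}u_{-m,-n}.
\end{equation}
\end{lemma}

\proof Let $\mathcal I_j$ be the set of matrices in $s^j\mathcal A$ whose diagonal blocks are $O(s^{j+2})$. It is closed under products, transposition and multiplication by $J$, and its elements are $O(s)$. For $j=0,2,4,\dots$ we construct a representation
\[
S\mathsf MS=U_jS\mathsf M_jSU_j^T,\qquad U_j\in1+\mathcal I_0,\quad U_j^TJU_j=J .
\]
Here $\mathsf M_j$ is symmetric, its off-diagonal blocks are $O(s^j)$, and its sections $|m|,|n|\le N$ are invertible at $s=0$. We begin with $U_0=1$ and $\mathsf M_0=\mathsf M$.

Given $\mathsf M_j$, elimination over $\C[[s]]$ yields $\mathsf M_j=\mathsf L_j\mathsf D_j\mathsf L_j^T$ with $\mathsf L_j=1+O(s^j)$. Then $S\mathsf L_jS^{-1}=1+Z$ with $Z\in\mathcal I_j$. For a matrix $Y$, let $Y^\triangle$ be its strictly upper part plus one half of its diagonal part. The equation
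\[
Y=J\big(JZ+Z^TJ+Z^TJZ-Y^TJY\big)^\triangle
\]
has an upper triangular solution $Y\in\mathcal I_j$, since each iteration gains a power of $s$. Adding $JY$ to its transpose, we find that $R=1+Y$ satisfies $R^TJR=(1+Z)^TJ(1+Z)$. So $Q=(1+Z)R^{-1}\in1+\mathcal I_j$ satisfies $Q^TJQ=J$. Because $R$ is upper triangular, $R'=S^{-1}RS=1+O(s^{j+2})$. We set
\[
U_{j+2}=U_jQ,\qquad \mathsf M_{j+2}=R'\mathsf D_jR'^T=\mathsf D_j+O(s^{j+2}).
\]
This completes the induction. The two sequences converge, to $U$ and $\mathsf D$.

The map $Y\mapsto S^{-1}YS|_{s=0}$ is a homomorphism from $\mathcal A$ to the lower triangular matrices. Put $s=0$ in $\mathsf M=(S^{-1}US)\mathsf D(S^{-1}US)^T$. By uniqueness of the factorization, $\mathsf D|_{s=0}=D$ and $U$ is mapped to $L$. Therefore $U^{-1}=JU^TJ$ is mapped to $L^{-1}$. This is \eqref{Lu}. \bull

We regard the columns of $U$ as the series
\[
g_m=\sum_nU_{nm}w^n=w^m+O(s).
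\]
They are invertible elements of the ring $\C[w,w^{-1}][[s]]$.

\subsection{What the Data Determine}

In the next two statements $V_1$ and $V_2$ are nondegenerate and have the same backscattering data. The indices $1,2$ refer to these potentials.

\begin{lemma}\label{products}
We have $D_1=D_2$, and $g_m^{(1)}g_{-m}^{(1)}=g_m^{(2)}g_{-m}^{(2)}$ for all $m$.
\end{lemma}

\proof Let $\Delta_N$ be the $N$-th block of $S\mathsf DSJ$. It is $s^{2N}$ times an invertible matrix over $\C[[s]]$. For a polynomial $\chi(t)$ with coefficients in $\C((s))$ and $\chi(0)=0$, consider
\begin{equation}\label{chi}
\sum_{N\ge0}\ \sum_{|m|=|n|=N}\big(\chi(\Delta_N)J\big)_{mn}\,g_mg_n .
\end{equation}
For $\chi(t)=t^p$ this is the Taylor series of $\kappa_p(w,w)$, by Lemma \ref{normal}. By Proposition \ref{powers} and linearity, \eqref{chi} is the same for both potentials.

Fix $N_0$ and put
\[
\theta(t)=1-\prod_{j=1,2}\ \prod_{N\le N_0}\det\big(1-t(\Delta_N^{(j)})^{-1}\big).
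\]
By the Cayley--Hamilton theorem, $\theta(\Delta_N^{(j)})=1$ for $N\le N_0$. On the other hand, $\theta$ is a polynomial in $s^{-2N_0}t$ over $\C[[s]]$ without constant term. So $\theta(\Delta_N^{(j)})=O(s^{2(N-N_0)})$ for $N>N_0$.

Take $\chi=\theta^p$ and $\chi=t\theta^p$ in \eqref{chi}, and let $p\to\infty$. Subtracting the results for consecutive values of $N_0$, we find that
\[
g_Ng_{-N}\qquad\text{and}\qquad\sum_{|m|=|n|=N}\mathsf D_{mn}g_mg_n
\]
are the same for both potentials. At $s=0$ the second expression is $\sum D_{mn}w^{m+n}$, which determines the $N$-th block of the symmetric matrix $D$. \bull

\begin{prop}\label{periodic}
If $M_1\ne M_2$ on harmonic polynomials, then $c_1^{(1)}(m)=c_1^{(2)}(m)$ for all $m\ge1$, and there is $l\ge2$ such that the sequence
\[
\big|c_l^{(1)}(m)-c_l^{(2)}(m)\big|,\qquad m\ge l,
\]
is periodic and not identically zero.
\end{prop}

\proof Put $B_m=g_m^{(2)}/g_m^{(1)}=1+O(s)$. By Lemma \ref{products},
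\begin{equation}\label{BB}
B_mB_{-m}=1,\qquad B_0=1 .
\end{equation}
Let $\mathcal R_\pm$ be the ring of series in which the coefficient of $w^{\pm e}$ is $O(s^e)$ for every $e\ge0$. Each ring contains the inverses of its elements of the form $1+O(s)$. For $m\ge0$, the condition $U\in\mathcal A$ gives $w^{-m}g_m\in\mathcal R_+$ and $w^mg_{-m}\in\mathcal R_-$. Thus $B_m\in\mathcal R_+$ and $B_{-m}\in\mathcal R_-$. By \eqref{BB}, every $B_m$ belongs to both rings. That is, its coefficient of $w^e$ is $O(s^{|e|})$ for all $e\in\Z$.

Let $a_{m,e}$ be the coefficient of $s^{|e|}w^e$ in $B_m$, so that $a_{m,0}=1$. Since $|e|+\lev(n-e,m)\ge\lev(n,m)$, the identity $g_m^{(2)}=B_mg_m^{(1)}$ gives
\begin{equation}\label{conv}
u_{nm}^{(2)}=\sum a_{m,e}\,u^{(1)}_{n-e,m},
\end{equation}
where the sum is over those $e$ with $|e|+\lev(n-e,m)=\lev(n,m)$.

If $a_{m,e}=0$ for all $m$ and all $e\ne0$, then $L_1=L_2$ by \eqref{Lu}. Since $D_1=D_2$, this would give $M_1=M_2$. So there is a least $l\ge1$ such that $a_{m,l}$ or $a_{m,-l}$ is nonzero for some $m$. By \eqref{BB} and the minimality of $l$,
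\begin{equation}\label{odd}
a_{-m,\pm l}=-a_{m,\pm l}.
\end{equation}
By \eqref{conv}, $u^{(1)}$ and $u^{(2)}$ agree at all levels below $l$. At level zero both are the identity. Hence
\[
u^{(2)}_{m+e,m}-u^{(1)}_{m+e,m}=a_{m,e}\qquad\text{if } |e|=\lev(m+e,m)=l .
\]
For $m\ge0$, we obtain from \eqref{Lu} and \eqref{odd}
\begin{align}
(L_2-L_1)_{m+l,m}&=a_{m,l},\qquad (L_2-L_1)_{-m-l,-m}=a_{-m,-l},\label{d1}\\
(L_2^{-1}-L_1^{-1})_{m+l,m}&=(-1)^la_{-m-l,l}=-(-1)^la_{m+l,l}.\label{d2}
\end{align}
By \eqref{d1} and reality, $a_{-m,-l}=\overline{a_{m,l}}$ for $m\ge0$. In view of \eqref{odd}, $a_{m,l}\ne0$ for some $m\ge0$.

Now use $L_2^{-1}-L_1^{-1}=-L_2^{-1}(L_2-L_1)L_1^{-1}$. It shows that $L_2^{-1}-L_1^{-1}$ vanishes below level $l$, and equals $L_1-L_2$ at level $l$. Comparing \eqref{d1} with \eqref{d2}, we get
\[
a_{m+l,l}=(-1)^la_{m,l},\qquad c_l^{(1)}(m+l)-c_l^{(2)}(m+l)=a_{m,l},\qquad m\ge0 .
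\]
Since $a_{0,l}=0$, the case $l=1$ is impossible. So $l\ge2$, and the coefficients $c_1(m)$, which have level one, agree. \bull

\section{Estimates for the Orthogonal Harmonic Polynomials}

For a potential with a definite edge we put $\|h\|_V^2=\int|V||h|^2$.

\begin{lemma}\label{norm}
Let $V$ have a definite edge. Choose points $x_1,\dots,x_r$, one in each component of $\Omega$. There is a measure $\mu$ on $\Omega$, whose density is bounded, continuous and positive, such that
\begin{equation}\label{equiv}
\|h\|_V^2\asymp\int|\nabla h|^2d\mu+\sum_{a=1}^r|h(x_a)|^2
\end{equation}
for all harmonic polynomials $h$. The norm $\|h\|_V$ controls the supremum of $|h|$ on every compact subset of $\Omega$. Its equivalence class does not change if $V$ is modified on such a subset.
\end{lemma}

\proof In case (i), let $\delta=\operatorname{dist}(\cdot,\partial\Omega)$. By the mean value property and the maximum principle, the integral of $\delta^\beta|h|^2$ over any layer $\{\delta<\epsilon\}$ controls $|h|^2$ on compact subsets. Hence $\|h\|_V^2\asymp\int_\Omega\delta^\beta|h|^2$.

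Take $d\mu=\delta^{\beta+2}dx$. Interior gradient estimates bound the right side of \eqref{equiv} by the left side. Conversely, Hardy's inequality in Lipschitz charts gives
\[
\int_\Omega\delta^\beta|h|^2\le C\int|\nabla h|^2d\mu+C\int_{\Omega'}|h|^2
\]
for some $\Omega'\Subset\Omega$. The last term is bounded by the right side of \eqref{equiv}: integrate $\nabla h$ along paths that start at the points $x_a$, and use the mean value property of $\nabla h$.

In case (ii), the sets $\Omega_t=\{\rho>t\}$, $0\le t\le\epsilon$, form a smooth family for small $\epsilon$. Let $\omega_{t,a}$ and $\mathcal G_{t,a}$ be the harmonic measure and the Green function of $\Omega_t$ at $x_a$. Then
\[
\int|h|^2d\omega_{t,a}=|h(x_a)|^2+2\int|\nabla h|^2\mathcal G_{t,a}.
\]
By Hopf's lemma and boundary regularity, on the component of $x_a$ the measure $\omega_{t,a}$ is comparable to arc length, and $\mathcal G_{t,a}\asymp\rho-t$ away from $x_a$. The constants are uniform in $t$. The logarithmic singularity at $x_a$ is absorbed by the mean value property of $\nabla h$. So
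\[
\int_{\partial\Omega_t}|h|^2\asymp\sum_a|h(x_a)|^2+\int(\rho-t)_+|\nabla h|^2 .
\]
Multiply by $\varphi(t)$ and integrate over $(0,\epsilon)$. By the coarea formula, the integral of $|V||h|^2$ over $\{0<\rho<\epsilon\}$ is comparable to the right side of \eqref{equiv}, where $\mu$ has density $\int_0^\epsilon\varphi(t)(\rho-t)_+\,dt$. As in case (i), that right side controls $|h|^2$ on compact subsets. \bull

\begin{definition}\label{regular}{\rm
A potential is \emph{regular} if it has a definite edge, it is nondegenerate, and there is a constant $C$ such that
\begin{equation}\label{quasi}
\|P_m\|_V\le C\|h\|_V\qquad\text{for all } m\ge1\text{ and } h\in h_m+\HH_{m-1}.
\end{equation}}
\end{definition}

\begin{lemma}\label{examples}
Let $W$ and $W'$ be as in Theorem \ref{threg}. Then $W$ is regular, and so are $\lambda W$ and $W+\lambda W'$ for all but countably many real $\lambda$.
\end{lemma}

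\proof Take $\zeta_0=0$. Put $W_*=W$ for the potentials $\lambda W$, and $W_*=W+|W'|$ for the potentials $W+\lambda W'$. Write $V=vW_*$, where $v=\lambda$ in the first case and $v=1$ outside $\operatorname{supp}W'$ in the second. By Lemma \ref{norm}, $\|h\|_V\asymp\|h\|_{W_*}$ if $V\ne0$.

The operator $\mathcal L=W_*^{1/2}G_{0,0}W_*^{1/2}$ on $L^2$ is compact, and nonnegative by \eqref{coercive}. The problem $\LS(0,0)$ is well posed when $1+v\mathcal L$ is invertible, and then
\[
M(h,\bar h')=\big((1+v\mathcal L)^{-1}v\,W_*^{1/2}h,\ W_*^{1/2}h'\big)_{L^2}.
\]
For $V=W$ this gives $M(h,\bar h)\asymp\|h\|_W^2$. So $W$ is nondegenerate. Since $P_m$ minimizes $M(h,\bar h)$ on $h_m+\HH_{m-1}$, \eqref{quasi} holds.

Let $\mathfrak H$ be the closure of $W_*^{1/2}\bigcup_N\HH_N$ in $L^2$, and let $\Pi_N$ be the orthogonal projection onto $W_*^{1/2}\HH_N$. Compress $(1+v\mathcal L)^{-1}v$ to $\mathfrak H$, and divide by $\lambda$ in the first case. The result has the form $1+\mathcal C(\lambda)$ with $\mathcal C(\lambda)$ compact. In the second case we use here that restriction to $\operatorname{supp}W'$ is compact on $\mathfrak H$, by Lemma \ref{norm} and normal families.

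The operator $1+\mathcal C(\lambda)$ is holomorphic outside a discrete set of complex $\lambda$, and it is positive definite at $\lambda=0$. By the analytic Fredholm theorem, $1+\mathcal C(\lambda)$ and all the operators $1+\Pi_N\mathcal C(\lambda)\Pi_N$ are invertible outside a countable set. For such real $\lambda\ne0$, $V$ is nondegenerate. The inverses are bounded uniformly in $N$, since $\Pi_N\mathcal C\Pi_N\to\mathcal C$ in norm. If $h\in h_m+\HH_{m-1}$, then $h-P_m\in\HH_{m-1}$, and $M(h-P_m,\cdot)=M(h,\cdot)$ on $\HH_{m-1}$. Hence $\|h-P_m\|_V\le C\|h\|_V$, which gives \eqref{quasi}. \bull

The next proposition says that the top coefficients of $P_m$ behave like those of a translate of $h_m$.

\begin{prop}\label{asymptotic}
For a regular potential there is a set $\mathcal N\subset\mathbb N$ of density one such that, for every $l\ge2$,
\[
c_l(m)-\frac{c_1(m)^l}{l!}\longrightarrow0,\qquad m\to\infty,\quad m\in\mathcal N .
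\]
\end{prop}

\proof Let $p_n$ be the monic holomorphic orthogonal polynomials of $\mu$, and let $\nu_n=\int|p_n|^2d\mu$. By Fej\'er's theorem their zeros lie in the convex hull of $\operatorname{supp}\mu$, and hence in $\DD$. By the extremal property of $p_n$,
\begin{equation}\label{nu}
\nu_n\le\int|x^jp_{n-j}|^2d\mu\le\nu_{n-j}.
\end{equation}
For holomorphic polynomials $p$ put
\[
\mathcal Q(p)=\int|p|^2d\mu+\sum_{a=2}^r\Big|\int_{x_1}^{x_a}p(x)\,dx\Big|^2 .
\]
Let $\tau_n\nu_n$ be the minimum of $\mathcal Q$ over monic polynomials of degree $n$. Then $\tau_n\ge1$.

The product $\tau_0\cdots\tau_N$ is the quotient of the Gram determinants of $\mathcal Q$ and of $L^2(\mu)$, on polynomials of degree at most $N$. The two forms differ by $r-1$ squares of functionals. The norms of these functionals are at most $C^{N+1}$, because $\mu$ dominates a multiple of area measure on some disc. Therefore
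\[
\sum_{n\le N}\log\tau_n\le C(N+1).
\]
It follows that $\{n:\tau_n>n\}$ has density zero. Let $\mathcal N=\{n+1:\tau_n\le n\}$.

Let $m=n+1\in\mathcal N$. The polynomial $n!\,\partial P_m$ is holomorphic and monic of degree $n$. Apply \eqref{quasi} and \eqref{equiv} with $h=(n!)^{-1}\int_{x_1}^xp$, where $p$ is the minimizer of $\mathcal Q$. We get $\int|n!\,\partial P_m|^2d\mu\le Cn\nu_n$. By \eqref{nu},
\[
n!\,\partial P_m=p_n+\sum_{j\ge1}\gamma_jp_{n-j},\qquad|\gamma_j|\le C\sqrt n .
\]
The coefficient of $x^{n-l}$ on the left is $n!\,c_l(m)/(n-l)!$. In $p_{n-j}$ it is $O(n^{l-j})$ for $j\le l$, and zero for $j>l$. In $p_n$ it is $(-1)^l$ times the $l$-th elementary symmetric function of the zeros. If $\xi_n\in\DD$ is the mean of the zeros, this equals $(-n\xi_n)^l/l!+O(n^{l-1})$. Thus, for each fixed $l\ge1$,
\[
c_l(m)=\frac{(-\xi_n)^l}{l!}+O(n^{-1/2}),\qquad m\in\mathcal N .
\]
The proposition follows. \bull

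\section{Unique Determination of the Electric Potential}\label{secpot}

We use Bukhgeim's theorem \cite{Bu} in the form proved in \cite{BIY}. {\it Let $q_1,q_2\in L^p(\DD)$, $p>2$. If the $H^1(\DD)$ solutions of $(-\Delta+q_j)\psi=0$, $j=1,2$, have the same set of Cauchy data on $\partial\DD$, then $q_1=q_2$.}

\begin{lemma}\label{cauchy}
Suppose that, for some $E\ge0$, $\LS(E,\zeta_0)$ is well posed for both potentials and $\mathsf M^{(1)}(E)=\mathsf M^{(2)}(E)$. Then $V_1=V_2$.
\end{lemma}

\proof Write $G=G_{E,\zeta_0}$. Let $\psi_1\in H^1(\DD)$ solve $(-\Delta+V_1-E)\psi_1=0$. Then $u=\psi_1+G*(V_1\psi_1)$ solves $(\Delta+E)u=0$ in $\DD$, and $\psi_2=u-G*T_2u$ solves $(-\Delta+V_2-E)\psi_2=0$. For $|x|>1/2$,
\[
\psi_1(x)-\psi_2(x)=\langle(T_2-T_1)u,\ G(x-\cdot)\rangle .
\]
Both $u$ and $G(x-\cdot)$ solve the Helmholtz equation in the disc of radius $1/2$. So they have expansions in the functions $h_m(\cdot,E)$ that converge uniformly on the supports of the potentials. Hence $\psi_1=\psi_2$ near $\partial\DD$. Interchanging the indices, we see that the Cauchy data for $q_j=V_j-E$ coincide. \bull

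\subsection{Potentials with a Definite Edge}

\noindent{\bf Proof of Theorems \ref{thpos} and \ref{threg}.}
By Lemma \ref{examples}, it suffices to consider two regular potentials with the same backscattering data. Suppose that $M_1\ne M_2$, and take $l$ from Proposition \ref{periodic}. Since $c_1^{(1)}=c_1^{(2)}$, Proposition \ref{asymptotic} shows that $c_l^{(1)}(m)-c_l^{(2)}(m)\to0$ along a set of density one. Such a set meets every arithmetic progression infinitely often. This contradicts Proposition \ref{periodic}. So $M_1=M_2$, and Lemma \ref{cauchy} with $E=0$ gives $V_1=V_2$. \bull

\subsection{Generic Potentials}

\noindent{\bf Proof of Theorem \ref{thgen}.}

\noindent{\bf The set $\mathcal O$:} Take $\zeta_0=0$. For $N\ge1$, let $\mathcal O_N$ be the set of $V\in\mathcal X$ such that $\LS(0,0)$ is well posed, $M$ is nondegenerate on $\HH_0,\dots,\HH_N$, and $D_{NN}=M(P_N,P_N)\ne0$. This set is open.

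It is also nonempty. Choose a real smooth $W$, supported in the disc, whose moments $\int Wx^a\bar x^b$ with $a+b\le2N$ are as follows: $1$ if $a=b$, $1/2$ if $\{a,b\}=\{0,2N\}$, and $0$ otherwise. For $V=tW$ we have $M(h,h')=t\int Whh'+O(t^2)$. So $tW\in\mathcal O_N$ for small $t\ne0$.

On a straight line in $\mathcal X$, the solution operator and the finitely many determinants that define $\mathcal O_N$ are meromorphic in the parameter, provided that the line contains a point of $\mathcal O_N$. Then only countably many points of the line lie outside $\mathcal O_N$. In particular $\mathcal O_N$ is dense. We put $\mathcal O=\bigcap_N\mathcal O_N$ and apply Baire's theorem.

\noindent{\bf Choice of $\zeta_0$:} Let $V_1\in\mathcal O$, and let $V_2$ have the same backscattering data. For large $\tau>0$, the number $\zeta_0=\zeta(i\tau)$ is real, and $\LS(-\tau^2,\zeta_0)$ is well posed for $V_2$, by a Neumann series. We choose $\tau$ so that this $\zeta_0$ can also be used for the nondegenerate potential $V_1$. This does not change the numbers $D_{NN}$, $N\ge1$.

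By the analytic Fredholm theorem, \eqref{wp} holds, and $T_2$ has at most a pole at $E=0$, with principal part of finite rank. Therefore the exterior powers of the operators $\mathsf M^{(j)}(k^2)$ on $\ell^2(\Z)$ satisfy
\begin{equation}\label{wedge}
\|\wedge^n\mathsf M^{(1)}\|\le C_n,\qquad \|\wedge^n\mathsf M^{(2)}\|\le C_nk^{-d},\qquad k\to0,
\end{equation}
with $d\ge0$ independent of $n$.

\noindent{\bf The eigenvalues:} For $V_1$ and $N\ge1$, the block $\Delta_N$ of the normal form has the two formal eigenvalues
\[
(k/2)^{2N}\big(D_{N,-N}\pm|D_{NN}|+O(k)\big).
\]
Their leading coefficients are distinct and nonzero. The block $\Delta_0$ is $D_{00}+O(k)$. Truncating the formal eigenvalues and eigenvectors given by Lemma \ref{normal}, we obtain approximate eigenvectors of the self-adjoint operator $F_1(k)$, with errors of any prescribed order in $k$. So, for fixed $N$ and small $k>0$, $F_1(k)$ has $2N+1$ distinct eigenvalues $\lambda_i$ with
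\[
|\lambda_i|\ge ck^{2N},\qquad \prod_i|\lambda_i|\asymp k^{2N(N+1)}.
\]

The product of any $2N+2$ eigenvalues of $F_j=S\mathsf M^{(j)}SJ$, counted with multiplicity, is bounded in modulus by
\[
\|\wedge^{2N+2}F_j\|\le|s|^{2N(N+1)+2N+2}\,\|\wedge^{2N+2}\mathsf M^{(j)}\| .
\]
For $j=1$, this and \eqref{wedge} show that the $\lambda_i$ are simple and that all other eigenvalues are $O(k^{2N+2})$. By Proposition \ref{powers}, the $\lambda_i$ are eigenvalues of $F_2$. The bound for $j=2$ now shows that, once one copy of each $\lambda_i$ is removed, all remaining eigenvalues of $F_2$ are $O(k^{2N+2-d})$.

Hence $F_1$ and $F_2$ have the same eigenvalues of modulus greater than $Ck^{2N+2-d}$, and these are simple for both. By Proposition \ref{powers}, the corresponding eigenprojections agree. It follows that
\[
\|F_1(k)-F_2(k)\|=O(k^{2N+2-d})\qquad\text{for every }N .
\]
Since $F_1-F_2$ is meromorphic at $k=0$, it vanishes. So $\mathsf M^{(1)}(E)=\mathsf M^{(2)}(E)$ for small $E>0$, and Lemma \ref{cauchy} gives $V_1=V_2$. \bull

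\section{Physical Considerations}

Backscattering data are what one device records when it serves both as source and as detector. Theorem \ref{thobs}(b) shows that the Aharonov--Bohm effect \cite{AB} is visible in these data, even when the total flux is zero. Its hypotheses are those of a plane section of the toroidal magnet in the experiment of Tonomura et al.\ \cite{To}: two components carry opposite fluxes, and the superconducting shield quantizes them in multiples of $\pi$. Some restriction on the fluxes is necessary. By reciprocity, $A$ and $-A$ always have the same backscattering data, and their fluxes agree modulo $2\pi$ only if they are multiples of $\pi$.

Our results have three limitations. They rely on analytic continuation in the energy, and we prove no stability estimate. The logarithm on which Proposition \ref{powers} rests is absent in three dimensions. Finally, we do not treat a pair of real potentials in which neither is generic and one is not regular. For nondegenerate pairs of this kind, Proposition \ref{periodic} shows that a periodic discrepancy is the only possible source of non-uniqueness.

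\end{document}
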